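\documentclass[12pt,a4paper]{article}
\usepackage[margin=1in,nohead]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[american]{babel}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title{Block partitions of vector sequences\\ and the Beck--Fiala constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Take a sequence of vectors in $\R^d$, each of $\ell_1$-norm at most 1, and a positive integer $q$.
We show that it can be cut at no more than $(q-1)d$ places, and the blocks can be dealt into $q$ parts, so that in every coordinate the sum of each part is within 1 of the average.
The number of cuts is optimal, and no smaller constant works for all $q$.
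For two parts, the sums can be made to differ by at most 1.
In particular, the constant 2 in the Beck--Fiala theorem can be replaced with the optimal value:
$$\sup_{\substack{d,m\in\Z^+,\ v_1,\ldots,v_m\in\R^d\\ \|v_1\|_1,\ldots,\|v_m\|_1\leq 1}}\ \ \min_{\eps\in\{-1,1\}^m}\ \big\|\eps_1v_1+\cdots+\eps_mv_m\big\|_\infty=1,$$
and every set system of maximum degree $t$ has discrepancy at most $t$.
\end{abstract}

\section{Introduction}
By a \emph{block} of a finite sequence we mean a possibly empty run of consecutive terms.
B\'ar\'any and Grinberg \cite{BG15} proved that for every $q$, a sequence of numbers in $[0,1]$ splits into $q$ blocks whose sums are pairwise within 1.
B\'ar\'any, Cs\'oka, K\'arolyi and T\'oth \cite{BCKT18} asked what remains of this in higher dimensions.
In their model, the partial sums are replaced with points of sets that meet every unit ball.
There the optimal constant is 2 on the line and at least $1+\sqrt2$ in the Euclidean plane, and Cs\'oka \cite{Csoka25} showed by a topological argument that it is at most $2\sqrt2$ in every Euclidean space.

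We study the question for the sequences of vectors themselves, and we obtain a bound that is both independent of the dimension and optimal.
Single blocks cannot be balanced once $d\geq2$, so we work with unions of few blocks.
Let $[m]=\{1,\ldots,m\}$.
A \emph{partition into $q$ parts} is a map $\chi$ from $[m]$ to a set of size $q$, and its \emph{parts} are the possibly empty sets $A_a=\chi^{-1}(a)$.
A \emph{cut} is an index $i<m$ with $\chi(i)\neq\chi(i+1)$.
Given $v_1,\ldots,v_m\in\R^d$, we write $v_{ij}$ for the $j$th coordinate of $v_i$, and $v(A)=\sum_{i\in A}v_i$.
Our main result is the following.

\begin{Theorem}\label{thm:main}
Let $q\in\Z^+$, and let $v_1,\ldots,v_m\in\R^d$ satisfy $\|v_i\|_1\leq1$ for all $i$.
Let $s\in\R^d$ be any vector with $\|v([m])-qs\|_\infty\leq1$, for example the average $v([m])/q$.
Then there is a partition into $q$ parts with at most $(q-1)d$ cuts such that
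$$\big\|v(A_a)-s\big\|_\infty\leq1\qquad\text{for every part }A_a.$$
\end{Theorem}

The theorem is sharp for all $q$ and $d$.
The one-term sequence $(e_1)$ with $s=0$ shows that the error 1 cannot be decreased.
With $s=-\eta e_1$ for small $\eta>0$, it shows that the condition on $s$ cannot be relaxed.
If $s$ is the average, the same sequence gives the lower bound $1-1/q$.
Finally, if the sequence consists of a long run of copies of $e_1$, then a long run of copies of $e_2$, and so on, then every part must meet every run, which takes $(q-1)d$ cuts.

The freedom in $s$ is useful.
Let $\one=(1,\ldots,1)$ and $s=(v([m])+\one)/q$.
Then no part falls below the average by more than $1-1/q$ in any coordinate.
If every $v_i$ is a standard basis vector and the average is integral, then all parts must have the same sum, which is Alon's necklace splitting theorem \cite{Alon87}.
If the vectors are arbitrary and $q=2$, then the two sums differ by at most 1 in each coordinate.
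This is the next statement.

\begin{Theorem}\label{thm:two}
Every sequence $v_1,\ldots,v_m\in\R^d$ with $\|v_i\|_1\leq1$ splits into $d+1$ blocks whose sums $b_0,\ldots,b_d$ satisfy $\|b_0-b_1+\cdots+(-1)^db_d\|_\infty\leq1$.
In particular, there are signs $\eps_i\in\{-1,1\}$ with $\|\sum_i\eps_iv_i\|_\infty\leq1$.
\end{Theorem}

The last assertion with 2 in place of 1 is the theorem of Beck and Fiala \cite{BF81}.
To our knowledge, no constant below 2 was known, even without a restriction on the cuts.
Their argument rounds an arbitrary point $y\in[-1,1]^m$ to signs with $\|\sum_i(\eps_i-y_i)v_i\|_\infty\leq2$, and in that generality the constant 2 is best possible.
Indeed, take $v_i=(1-\eta)e_i+\eta e_{m+1}$ and $y_i=-1+\eta$, where $\eta$ is small and $m\eta^2\geq2$.
Thus Theorem~\ref{thm:two} has to use the symmetry of the point $y=0$.
It does not follow from the recent proof of the Koml\'os conjecture by Guo, Fang and Lu \cite{GFL26} either, as the Koml\'os constant is at least $1+\sqrt2$ \cite{Kun23}.

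The \emph{discrepancy} of a finite set system is the minimum of $\max_H|\sum_{i\in H}\eps_i|$ over all signings $\eps$ of its points, where $H$ runs over the sets.

\begin{Theorem}\label{thm:sets}
Suppose that every point of a set system lies in at most $t$ sets.
Then its discrepancy is at most $t$, and it is at most $t-1$ if $t\geq4$.
Moreover, for every $q$ the points can be colored with $q$ colors so that the number of points of each color in each set $H$ is within $t$ of $|H|/q$.
\end{Theorem}

The triangle and the Fano plane show that the largest possible discrepancies for $t=1,2,3,4$ are therefore exactly $1,2,3,3$.
The bound $2t-1$ of \cite{BF81} was previously improved to $2t-3$ for $t\geq3$ \cite{BH97} and to $2t-\log^*t$ for large $t$ \cite{Bukh16}; for $q$ colors the corresponding bound was $2t$ \cite{DS03}.
For large $t$, the bound $O(\sqrt t)$ of \cite{GFL26} is of course better than ours.
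The estimate $6.9013\sqrt t$ of Akbas and Sra \cite{AS26} drops below $t-1$ at $t=50$.

The method gives two further results when $q$ is a prime power.
The first one is about necklaces with weighted beads.
It has the same conclusion as the theorem of \cite{BG15}, in every dimension.

\begin{Theorem}\label{thm:color}
Let $q$ be a prime power, and suppose that each $v_i\in[-1,1]^d$ has at most one nonzero coordinate.
Then there is a partition into $q$ parts with at most $(q-1)d$ cuts such that $\|v(A_a)-v(A_b)\|_\infty\leq1$ for all $a,b$.
\end{Theorem}

The second one dispenses with additivity.
For a map $f$ from the subsets of $[m]$ to $\R^d$, let $w_{ij}=\max_A|f_j(A\cup\{i\})-f_j(A\setminus\{i\})|$.

\begin{Theorem}\label{thm:nonadd}
Let $q$ be a prime power, and suppose that $\sum_jw_{ij}\leq1$ for all $i$.
Then there is a partition into $q$ parts with at most $(q-1)d$ cuts such that $\|f(A_a)-f(A_b)\|_\infty\leq2$ for all $a,b$.
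If $q=2$, then the bound 2 can be replaced with 1.
\end{Theorem}

The earlier bounds for general set functions \cite{DF25,HMMS26} grow with the size of the system; see \cite{ARW26} for a discussion of the Beck--Fiala setting.

As in \cite{Csoka25}, we do not round a continuous solution at the end, but build the discrete problem into the map to which a topological theorem is applied.
The count of large coordinates comes from \cite{BF81}, and the reduction to primes follows \cite{Alon87}.
Discrete necklaces were treated by labeling arguments in \cite{Pal09,Meu14}.
Our main tool, Lemma~\ref{lem:label}, is a relative of Fan's lemma \cite{Fan52}, and its use of two labeling rules resembles \cite{Mat04}.
It can also be viewed as a topological extension of Seymour's theorem \cite{Sey74} that a minimal non-2-colorable hypergraph has at least as many edges as vertices.

\section{Proof of the main result}

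We need three lemmas.
In the first one, $K$ is a finite polytopal complex, and $G$ is a finite group.
It acts linearly on a real vector space $V$, and it acts on $K$ by affine maps so that no element other than the identity maps a nonempty face to itself.
All faces below are nonempty.

A \emph{labeling} assigns to each vertex $y$ of $K$ a finite, possibly empty, set $\Lambda(y)\subset V$ such that $\Lambda(gy)=g\Lambda(y)$ for all $g\in G$.
For a face $\sigma$, let $C(\sigma)$ be the convex cone generated by the labels of its vertices, with $C(\sigma)=\{0\}$ if there are none.
We call $\sigma$ \emph{flat} if $C(\sigma)$ is a linear subspace, and \emph{critical} if it is flat and $\dim C(\sigma)\geq\dim\sigma$.
For example, a vertex without labels is critical.

\begin{Lemma}\label{lem:label}
If $\dim K\leq\dim V$ and no face is critical, then there is a continuous equivariant map $F\colon K\to V\setminus\{0\}$.
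Moreover, $F(\sigma)\subseteq C(\sigma)$ whenever none of the faces of $\sigma$, including $\sigma$ itself, is flat.
\end{Lemma}
\begin{proof}
We define a vector $z_\sigma\in V$ for every face $\sigma$.
The choice is made for one face in each orbit, and extended by $z_{g\sigma}=gz_\sigma$.
First, for the faces that are not flat, choose $z_\sigma\in C(\sigma)$ with $-z_\sigma\notin C(\sigma)$.
Then take the orbits of flat faces one by one, and choose $z_\sigma$ outside every proper subspace that is spanned by vectors defined at earlier stages.
These subspaces form a finite $G$-invariant family, so the choice is possible, and all vectors of the new orbit avoid them.

Let $F$ map the barycenter of $\sigma$ to $z_\sigma$, and let it be affine on the simplices of the barycentric subdivision.
Then $F$ is continuous and equivariant, and the last assertion holds.
Suppose that $F$ has a zero.
Then there are faces $\sigma_0\subset\cdots\subset\sigma_\ell$ with $\dim\sigma_i=i$, and nonnegative numbers $c_i$, not all zero, such that
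\begin{equation}\label{eq:zero}
c_0z_{\sigma_0}+\cdots+c_\ell z_{\sigma_\ell}=0.
\end{equation}

Assume first that $c_i>0$ for some flat $\sigma_i$.
The faces of the chain lie in different orbits.
Among the flat ones with a positive coefficient, let $\sigma_r$ be the one whose vector was defined last.
Let $\sigma_k$ be the smallest flat face of the chain, so $k\leq r$.
The $k$ vectors $z_{\sigma_0},\ldots,z_{\sigma_{k-1}}$ lie in the subspace $C(\sigma_k)$, whose dimension is less than $k$ because $\sigma_k$ is not critical.
Hence they are linearly dependent, and the $\ell$ vectors $z_{\sigma_i}$ with $i\neq r$ span a space of dimension at most $\ell-1<\dim V$.
By \eqref{eq:zero}, the vector $z_{\sigma_r}$ lies in the span of those among them that have a positive coefficient.
All of these were defined before $z_{\sigma_r}$, which contradicts its choice.

So no face with a positive coefficient is flat.
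Let $\sigma_r$ be the largest face with a positive coefficient.
Then \eqref{eq:zero} gives $-z_{\sigma_r}\in C(\sigma_r)$, again a contradiction.
\end{proof}

From now on, the parts are indexed by the elements of an abelian group $G$ of order $q\geq 2$, and $N=(q-1)d$.
We may assume that $m>N$, as we can append items that have no effect on any value, and deleting them afterwards creates no new cuts.

Let $\Delta$ be the simplex with vertex set $G$, on which $G$ acts by translation.
A face $\sigma$ of $\Delta^m$ is a list $(S_1,\ldots,S_m)$ of nonempty subsets of $G$.
Its vertices are the partitions $\chi$ with $\chi(i)\in S_i$ for all $i$, and $\dim\sigma=\sum_i(|S_i|-1)$.
We call $i$ \emph{free} in $\sigma$ if $|S_i|\geq2$.
Let $K_N$ be the subcomplex formed by those faces of dimension at most $N$ whose vertices all have at most $N$ cuts.
Since $m>N$, each of its faces has an item that is not free, and so no nonzero element of $G$ maps a face of $K_N$ to itself.

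Let $E_N$ be the join of $N+1$ copies of the discrete set $G$.
It is an $(N-1)$-connected complex with a free action of $G$.

\begin{Lemma}\label{lem:necklace}
There is a continuous equivariant map $\pi\colon E_N\to K_N$.
\end{Lemma}
\begin{proof}
Given a point $t_0g_0\oplus\cdots\oplus t_Ng_N$ of $E_N$, divide $[0,m]$ into consecutive intervals of lengths $mt_0,\ldots,mt_N$, and give them to $g_0,\ldots,g_N$, respectively.
The lengths of the pieces of $[i-1,i]$ received by the elements of $G$ form a point of $\Delta$.
These $m$ points define $\pi$, a continuous equivariant map to $\Delta^m$.

Let $(S_1,\ldots,S_m)$ be the smallest face containing the image point.
At least $|S_i|-1$ of the $N$ division points lie in $(i-1,i)$, so the face has dimension at most $N$.
For any of its vertices $\chi$, we can pick a point in each $(i-1,i)$ that is not a division point and is given to $\chi(i)$.
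Every cut of $\chi$ requires a division point between two consecutive chosen points, so $\chi$ has at most $N$ cuts.
\end{proof}

Let $W=\{y\in\R^G:\sum_ay_a=0\}$, where $G$ acts by permuting the coordinates.
Then $\dim W^d=N$.
For $q=2$, the space $W^d$ is just $\R^d$ with the antipodal action.

\begin{Lemma}\label{lem:critical}
If $q$ is a prime, then every labeling of $K_N$ with labels in $W^d$ has a critical face.
\end{Lemma}
\begin{proof}
Otherwise Lemmas~\ref{lem:label} and~\ref{lem:necklace} give an equivariant map from $E_N$ to the unit sphere of $W^d$.
This sphere has dimension $N-1$, and $G$ acts freely on it because $q$ is a prime.
By Dold's theorem \cite{Dold83}, there is no equivariant map from an $(N-1)$-connected free $G$-complex to a free $G$-complex of dimension $N-1$.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{thm:main}.}
The case $q=1$ is trivial.
We first show that if the theorem holds for $q_1$ and $q_2$, then it holds for $q=q_1q_2$.
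Apply it with $q_1$ parts and the vector $q_2s$.
Each resulting part $A$ satisfies $\|v(A)-q_2s\|_\infty\leq1$.
So we can apply the theorem to the subsequence indexed by $A$, with $q_2$ parts and the vector $s$.
A cut of the final partition is a cut of the first partition or a cut in one of the subsequences.
Thus there are at most $(q_1-1)d+q_1(q_2-1)d=(q-1)d$ cuts.

Now let $q$ be a prime.
For a partition $\chi$, let $u_{j,a}(\chi)$ be the $j$th coordinate of $v(A_a)-s$.
By the assumption on $s$,
\begin{equation}\label{eq:total}
\Big|\sum_{a\in G}u_{j,a}(\chi)\Big|\leq1\qquad\text{for all $j$ and $\chi$.}
\end{equation}
Let $\bar e_{j,a}\in W^d$ be the orthogonal projection of the $a$th basis vector of $\R^G$ to $W$, placed in the $j$th copy of $W$.
For fixed $j$, the only linear relation among these vectors, up to scaling, is $\sum_a\bar e_{j,a}=0$.
Give the vertex $\chi$ of $K_N$ the label $\bar e_{j,a}$ whenever $u_{j,a}(\chi)>1$, and the label $-\bar e_{j,a}$ whenever $u_{j,a}(\chi)<-1$.
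This is a labeling, and our task is to find a vertex without labels.

By Lemma~\ref{lem:critical}, there is a critical face $\sigma=(S_1,\ldots,S_m)$.
Let $P_j$ be the set of those $a$ for which $u_{j,a}>1$ at some vertex of $\sigma$, and let $R_j$ be the set of those for which $u_{j,a}<-1$ at some vertex of $\sigma$.
Let $C_j$ be the cone generated by the vectors $\bar e_{j,a}$ with $a\in P_j$ and $-\bar e_{j,a}$ with $a\in R_j$.
Then $C(\sigma)=C_1\oplus\cdots\oplus C_d$, and each $C_j$ is a linear subspace because $\sigma$ is flat.
Put
$$\mu_j=\sum_{i=1}^m(|S_i|-1)\,|v_{ij}|.$$
Since $\|v_i\|_1\leq1$, we have $\sum_j\mu_j\leq\dim\sigma$.

\textit{Claim.} If $P_j\cup R_j\neq\emptyset$, then $\dim C_j<\mu_j$.

\textit{Proof of Claim.}
The subspace $C_j$ contains the negative of the sum of its generators.
Therefore there is a relation
$$\sum_{a\in P_j}\alpha_a\bar e_{j,a}-\sum_{a\in R_j}\beta_a\bar e_{j,a}=0$$
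with positive coefficients.
If we set the missing coefficients to zero, then $\alpha_a-\beta_a$ does not depend on $a$.
According to the sign of this constant, we have $P_j=R_j$, or $P_j=G$, or $R_j=G$.

Suppose that $P_j=R_j$.
For $a\in P_j$, the function $u_{j,a}$ takes two values on the vertices of $\sigma$ that differ by more than 2.
It can only be changed by the free items $i$ with $a\in S_i$, so the sum of $|v_{ij}|$ over these items exceeds 2.
Summing over $a\in P_j$, and using $|S_i|\leq2(|S_i|-1)$ for free items, we get
$$2\dim C_j\leq2|P_j|<\sum_{i\text{ free}}|S_i|\,|v_{ij}|\leq2\mu_j.$$

Suppose that $P_j=G$.
Fix a vertex $\chi$ of $\sigma$, and consider the $q$ differences $\max u_{j,a}-u_{j,a}(\chi)$, where each maximum is taken over the vertices of $\sigma$.
Each difference is a sum of contributions of the free items.
If $v_{ij}\geq0$, then the free item $i$ contributes $v_{ij}$ for every $a\in S_i\setminus\{\chi(i)\}$.
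If $v_{ij}<0$, then it contributes $|v_{ij}|$ for $a=\chi(i)$ only.
So the differences add up to at most $\mu_j$, and \eqref{eq:total} yields
$$q<\sum_{a\in G}\max u_{j,a}\leq1+\mu_j.$$
Hence $\dim C_j\leq q-1<\mu_j$.
The case $R_j=G$ follows by negating $s$ and all the $v_i$.
This proves the Claim.

If $P_j\cup R_j=\emptyset$, then $\dim C_j=0\leq\mu_j$.
So if any vertex of $\sigma$ had a label, the Claim would give
$$\dim C(\sigma)=\sum_j\dim C_j<\sum_j\mu_j\leq\dim\sigma,$$
although $\sigma$ is critical.
Thus $\sigma$ has a vertex without labels, and this vertex is the required partition.
\qed
\bigskip

Theorem~\ref{thm:two} was derived from Theorem~\ref{thm:main} in the introduction.
\bigskip

\noindent\textbf{Proof of Theorem~\ref{thm:sets}.}
Let the sets be $H_1,\ldots,H_d$, and let $v_{ij}=1/t$ if $i\in H_j$ and $v_{ij}=0$ otherwise.
Theorem~\ref{thm:two} gives the bound $t$ on the discrepancy, and Theorem~\ref{thm:main} gives the statement about $q$ colors.

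Let $t\geq4$ and $q=2$.
We view the vertices of $K_d$ as signings $\eps$, and write $\eps(H)=\sum_{i\in H}\eps_i$.
Give $\eps$ the label $e_j$ whenever $\eps(H_j)\geq t$, and the label $-e_j$ whenever $\eps(H_j)\leq-t$.
Let $\sigma$ be a critical face, and let $I$ be its set of free points.
As $\sigma$ is flat, the labels occurring on it are $\pm e_j$ for $j$ in some set $J$, and $|J|\geq|I|$.
For $j\in J$, the sum $\eps(H_j)$ varies by at least $2t$ on $\sigma$, so $|H_j\cap I|\geq t$.
Therefore
$$t|J|\leq\sum_{j\in J}|H_j\cap I|\leq t|I|\leq t|J|,$$
and $|H_j\cap I|=t$ for all $j\in J$.
It follows that the fixed signs on $H_j\setminus I$ add up to zero.
Hence a vertex of $\sigma$ has a label only if it is constant on $H_j\cap I$ for some $j\in J$.

It remains to color $I$ with two colors so that none of the sets $H_j\cap I$, $j\in J$, is monochromatic.
If this is impossible, take a minimal non-2-colorable subfamily.
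It has no repeated sets, it is $t$-uniform, its degrees are at most $t$, and by Seymour's theorem \cite{Sey74} it has at least as many sets as covered points.
So it is $t$-regular.
But every $t$-uniform $t$-regular hypergraph with $t\geq4$ is 2-colorable, by a theorem of Thomassen \cite{Tho92}; see also \cite{HY13}.
\qed
\bigskip

Without the bound on the number of blocks, Theorem~\ref{thm:two} can also be read off from Fan's lemma, and this may be the quickest way to check it.
Mark a vertex $\eps$ of the cube $[-1,1]^m$ with $\pm j$ whenever $\pm\sum_i\eps_iv_{ij}>1$.
If some mark occurs on a proper face without its negative, label the face with such a mark.
Label every other proper face $\sigma$ with one of $\pm(d+1+\dim\sigma)$, and make all the choices antipodally.
Nested faces never receive opposite labels.
By Fan's lemma \cite{Fan52}, there is a chain of $m$ proper faces whose labels have distinct absolute values.
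Append the cube itself, and let $k$ be the dimension of the first face on which the marks come in opposite pairs.
Its $k$ predecessors supply $k$ different coordinates $j$, and for each of them the sum of $|v_{ij}|$ over the $k$ free items exceeds 1.
As $\|v_i\|_1\leq1$, this forces $k=0$, and we have found an unmarked vertex.

\section{Proof of the pairwise bounds}

In Theorems~\ref{thm:color} and~\ref{thm:nonadd}, the common level of the parts is not known in advance.
We treat it as an extra variable $x$, which plays the role of the vector $s$ in \cite{Csoka25}.
Let $q=p^r$ with $p$ a prime, $G=(\Z/p\Z)^r$, and $Q=[-M,M]^d$ for some $M>0$.
The group acts trivially on $Q$, and it acts on $V=(\R^G)^d$ by translating the second index of the basis vectors $e_{j,a}$.
The following lemma is a version with parameters of the standard Borsuk--Ulam theorem for these groups; see for example \cite{Sar00}.

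\begin{Lemma}\label{lem:param}
Let $F\colon E_N\times Q\to V$ be continuous and equivariant.
Suppose that $x_jF_{j,a}(y,x)\leq0$ for all $a$ whenever $|x_j|=M$.
Then $F$ has a zero.
\end{Lemma}
\begin{proof}
We use cohomology with coefficients in $\F_p$.
Let $B=E_N/G$, and let $\xi$ be the vector bundle over $B$ associated with $W^d$.
The representation $W$ is a sum of nontrivial characters, which are real if $p=2$ and complex if $p$ is odd.
Hence the Euler class of $W^d$ is a product of nonzero linear forms in the polynomial part of $H^*(BG)$, and it is nonzero.
As $E_N$ is $(N-1)$-connected, the map $H^N(BG)\to H^N(B)$ is injective.
Thus $e(\xi)\neq0$.

Since $V=W^d\oplus\R^d$, the map $F$ is a section of the bundle $\xi\oplus\R^d$ over $B\times Q$.
Suppose that it has no zero.
Then its relative Euler class in $H^{N+d}(B\times Q,B\times\partial Q)$ vanishes.
Let $F^0$ be the section with $F^0_{j,a}(y,x)=-x_j$.
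By the boundary condition, the segment between $F$ and $F^0$ avoids zero over $B\times\partial Q$, so the two sections have the same relative Euler class.
But $F^0$ is the sum of the zero section of $\xi$ and the section $-x$ of the trivial bundle.
So its relative Euler class is the cross product of $e(\xi)$ with a generator of $H^d(Q,\partial Q)$, which is nonzero by the K\"unneth formula.
\end{proof}

\noindent\textbf{Proof of Theorems~\ref{thm:color} and~\ref{thm:nonadd}.}
We begin with the last statement of Theorem~\ref{thm:nonadd}, where $q=2$.
Give a vertex of $K_d$ the label $\pm e_j$ whenever $\pm(f_j(A_0)-f_j(A_1))>1$.
Moving item $i$ changes this difference by at most $2w_{ij}$.
So if both $e_j$ and $-e_j$ occur on a face, then $\sum_{i\text{ free}}w_{ij}>1$.
Consequently, a flat face $\sigma$ on which some label occurs has $\dim C(\sigma)<\dim\sigma$.
The critical face given by Lemma~\ref{lem:critical} thus has a vertex without labels, as required.

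We prove the remaining statements together.
For Theorem~\ref{thm:nonadd}, put $T=2$.
For Theorem~\ref{thm:color}, put $T=1$ and $f(A)=v(A)$, so that $w_{ij}=|v_{ij}|$.
Fix $\delta>0$, and let $M$ be a multiple of $\delta$ larger than $\max_A\|f(A)\|_\infty+T/2+\delta$.
Subdivide $Q$ into cubes of side $\delta$, and let $K=K_N\times Q$.
Then $\dim K\leq N+d=\dim V$.
Give a vertex $(\chi,x)$ of $K$ the label $\pm e_{j,a}$ whenever
$$\pm\big(f_j(A_a)-x_j\big)>T/2+\delta.$$
A vertex without labels gives a partition with $\|f(A_a)-f(A_b)\|_\infty\leq T+2\delta$ for all $a,b$.
There are finitely many partitions, so it suffices to find such a vertex for every $\delta$.

On a face contained in $\{x_j=-M\}$, all the labels $e_{j,a}$ occur, and none of the labels $-e_{j,a}$ does.
The opposite holds on $\{x_j=M\}$.
In particular, no such face is flat.
If there were no critical face, then the map of Lemma~\ref{lem:label}, composed with $\pi\times\mathrm{id}_Q$, would contradict Lemma~\ref{lem:param}.
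So let $\sigma\times\tau$ be a critical face, where $\sigma=(S_1,\ldots,S_m)$.

Call a pair $(j,a)$ \emph{active} if both $e_{j,a}$ and $-e_{j,a}$ occur on this face.
Every label that occurs belongs to an active pair, and the number $h$ of active pairs is at least $\dim\sigma+\dim\tau$.
On $\tau$, each $x_j$ varies by at most $\delta$.
So for an active pair, $f_j(A_a)$ varies by more than $T$ on the vertices of $\sigma$, and hence
\begin{equation}\label{eq:active}
\sum_{i\text{ free},\ a\in S_i}w_{ij}>T.
\end{equation}

In the case of Theorem~\ref{thm:nonadd}, if $h>0$, then summing \eqref{eq:active} over the active pairs gives
$$2h<\sum_{i\text{ free}}|S_i|\leq2\dim\sigma\leq2h.$$
Therefore $h=0$, and the face has a vertex without labels.

In the case of Theorem~\ref{thm:color}, assign to each item $i$ a type $j$ such that $v_i$ is a multiple of $e_j$.
By \eqref{eq:active}, for every active pair $(j,a)$ there are at least two free items $i$ of type $j$ with $a\in S_i$.
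Thus
$$2h\leq\sum_{i\text{ free}}|S_i|\leq2\dim\sigma\leq2h,$$
and equality holds throughout.
In particular, $\tau$ is a single point $x$, and $|S_i|=2$ for every free item.
Regard a free item $i$ of type $j$ with $S_i=\{a,b\}$ as an edge between $(j,a)$ and $(j,b)$.
Equality also shows that these edges form a 2-regular multigraph on the active pairs.

Orient every cycle of this multigraph cyclically.
Put a free item $i$ of type $j$ into the part at the head of its edge if $v_{ij}\geq0$, and into the part at the tail otherwise.
This defines a vertex $\chi$ of $\sigma$.
For an active pair $(j,a)$, the incoming item is placed so as to maximize $f_j(A_a)$, and the outgoing item so as to minimize it.
Hence the value of $f_j(A_a)$ at $\chi$ is within 1 of both its maximum and its minimum over the vertices of $\sigma$.
If $(\chi,x)$ had a label, then the opposite label would also occur on the face, and the two values would differ by more than 1.
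So $(\chi,x)$ has no label.
\qed
\bigskip

If $q$ is a power of 2, then repeated halving by Theorem~\ref{thm:two} uses $(q-1)d$ cuts and brings every part within $1/2+1/4+\cdots+1/q=1-1/q$ of the average, which is optimal.
For other values of $q$, we only know that the best bound on the distance from the average lies between $1-1/q$ and 1.
We have not determined the best constant in Theorem~\ref{thm:nonadd} for $q\geq3$, nor whether Theorem~\ref{thm:color} holds when $q$ is not a prime power.
Our proofs do not give an efficient algorithm, and it would be interesting to know whether the signs in Theorem~\ref{thm:two} can be found in polynomial time when the number of blocks is not restricted.

\begin{thebibliography}{99}

\bibitem{AS26}
Emrullah Akbas and Suvrit Sra.
\newblock Tighter bounds on Koml\'os discrepancy: existence and algorithmic results.
\newblock arXiv:2609.27172, 2026.

\bibitem{Alon87}
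Noga Alon.
\newblock Splitting necklaces.
\newblock {\em Advances in Mathematics}, 63:247--253, 1987.

\bibitem{ARW26}
Tatiana Rocha Avila, Lars Rohwedder, and Leo Wennmann.
\newblock Non-additive discrepancy: coverage functions in a Beck--Fiala setting.
\newblock arXiv:2602.09948, 2026.

\bibitem{BCKT18}
Imre B\'ar\'any, Endre Cs\'oka, Gyula K\'arolyi, and G\'eza T\'oth.
\newblock Block partitions: an extended view.
\newblock {\em Acta Mathematica Hungarica}, 155:36--46, 2018.

\bibitem{BG15}
Imre B\'ar\'any and Victor~S. Grinberg.
\newblock Block partitions of sequences.
\newblock {\em Israel Journal of Mathematics}, 206:155--164, 2015.

\bibitem{BF81}
J\'ozsef Beck and Tibor Fiala.
\newblock ``Integer-making'' theorems.
\newblock {\em Discrete Applied Mathematics}, 3:1--8, 1981.

\bibitem{BH97}
Debe Bednarchak and Martin Helm.
\newblock A note on the Beck--Fiala theorem.
\newblock {\em Combinatorica}, 17:147--149, 1997.

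\bibitem{Bukh16}
Boris Bukh.
\newblock An improvement of the Beck--Fiala theorem.
\newblock {\em Combinatorics, Probability and Computing}, 25:380--398, 2016.

\bibitem{Csoka25}
Endre Cs\'oka.
\newblock Block partitions in higher dimensions.
\newblock {\em Discrete \& Computational Geometry}, 2025. arXiv:2310.18624.

\bibitem{DS03}
Benjamin Doerr and Anand Srivastav.
\newblock Multicolour discrepancies.
\newblock {\em Combinatorics, Probability and Computing}, 12:365--399, 2003.

\bibitem{Dold83}
Albrecht Dold.
\newblock Simple proofs of some Borsuk--Ulam results.
\newblock {\em Contemporary Mathematics}, 19:65--69, 1983.

\bibitem{DF25}
Max Dupr\'e la Tour and Kaito Fujii.
\newblock Discrepancy and fair division for non-additive valuations.
\newblock Preprint, 2025.

\bibitem{Fan52}
Ky Fan.
\newblock A generalization of Tucker's combinatorial lemma with topological applications.
\newblock {\em Annals of Mathematics}, 56:431--437, 1952.

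\bibitem{GFL26}
Shengtao Guo, Ethan~X. Fang, and Junwei Lu.
\newblock Vector balancing via directional total variation.
\newblock arXiv:2609.11189, 2026.

\bibitem{HY13}
Michael~A. Henning and Anders Yeo.
\newblock 2-colorings in $k$-regular $k$-uniform hypergraphs.
\newblock {\em European Journal of Combinatorics}, 34:1192--1202, 2013.

\bibitem{HMMS26}
Alexandros Hollender, Pasin Manurangsi, Raghu Meka, and Warut Suksompong.
\newblock Discrepancy beyond additive functions with applications to fair division.
\newblock In {\em Innovations in Theoretical Computer Science (ITCS)}, 2026.

\bibitem{Kun23}
Dmitriy Kunisky.
\newblock The discrepancy of unsatisfiable matrices and a lower bound for the Koml\'os conjecture constant.
\newblock {\em SIAM Journal on Discrete Mathematics}, 37:586--603, 2023.

\bibitem{Mat04}
Ji\v{r}\'{\i} Matou\v{s}ek.
\newblock A combinatorial proof of Kneser's conjecture.
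\newblock {\em Combinatorica}, 24:163--170, 2004.

\bibitem{Meu14}
Fr\'ed\'eric Meunier.
\newblock Simplotopal maps and necklace splitting.
\newblock {\em Discrete Mathematics}, 323:14--26, 2014.

\bibitem{Pal09}
D\"om\"ot\"or P\'alv\"olgyi.
\newblock Combinatorial necklace splitting.
\newblock {\em Electronic Journal of Combinatorics}, 16:R79, 2009.

\bibitem{Sar00}
Karanbir~S. Sarkaria.
\newblock Tverberg partitions and Borsuk--Ulam theorems.
\newblock {\em Pacific Journal of Mathematics}, 196:231--241, 2000.

\bibitem{Sey74}
Paul~D. Seymour.
\newblock On the two-colouring of hypergraphs.
\newblock {\em Quarterly Journal of Mathematics}, 25:303--312, 1974.

\bibitem{Tho92}
Carsten Thomassen.
\newblock The even cycle problem for directed graphs.
\newblock {\em Journal of the American Mathematical Society}, 5:217--229, 1992.

\end{thebibliography}

\end{document}
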